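\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[arrow,matrix]{xy}
\usepackage{hyperref}

\title{Fibering a manifold over an aspherical one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\MAF}{MAF}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\Sect}{Sect}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}
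\newcommand{\calc}{\mathcal{C}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\bfS}{\mathbf{S}}
\newcommand{\bfW}{\mathbf{W}}
\newcommand{\bfWh}{\mathbf{Wh}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{addendum}[theorem]{Addendum}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\begin{document}

\begin{abstract}
Let $B$ be a closed smooth aspherical $n$-manifold whose fundamental group
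satisfies the Farrell-Jones Conjecture, and let $M$ be a closed smooth manifold
of dimension at least $\max\{3n+7,4n+4\}$. We determine when a map $M\to B$ is
homotopic to the projection of a smooth or of a topological fiber bundle. Beyond
the obstructions to fibering approximately there is exactly one more. It lies in
the homology of the projectivized tangent bundle of $B$, with coefficients in
the Whitehead spectrum of the fiber. On the way we prove the MAF Rigidity
Conjecture of Hughes-Taylor-Williams in dimensions at least five, for every
closed aspherical PL base satisfying the Farrell-Jones Conjecture.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{The fibering problem}

When is a map $p\colon M\to B$ between closed manifolds homotopic to the
projection of a fiber bundle? For $B=S^1$ and $\dim M\ge 6$ the answer is due to
Browder-Levine~\cite{BrL}, Farrell~\cite{Fa} and Siebenmann~\cite{Si}. Over an
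aspherical base of any dimension, Farrell, L\"uck and Steimle~\cite{FLS18}
studied the weaker requirement that $p$ be homotopic to a manifold approximate
fibration (MAF). They note that genuine bundles bring in higher Whitehead
groups, and they express the hope that the problem has a good answer when the
dimensions are suitably restricted. This paper gives such an answer.

Two questions separate approximate fibering from fibering. First, a homotopy
class might contain inequivalent MAFs, of which only some deform to bundles. The
MAF Rigidity Conjecture of Hughes-Taylor-Williams~\cite{HTW95} predicts that
this does not happen, and they proved it when $B$ has non-positive sectional
curvature. Second, one has to decide whether a given MAF deforms to a bundle, a
question taken up in~\cite{HTW90}. We treat both.

Throughout, $\CAT$ stands for $\Diff$ or $\Top$. A MAF is only required to be
continuous, also when $\CAT=\Diff$. We write FJC for the $K$- and $L$-theoretic
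Farrell-Jones Conjecture with coefficients in additive categories. It holds, for
example, for hyperbolic groups, CAT(0)-groups, solvable groups and lattices in
almost connected Lie groups; see~\cite[Section~2]{FLS18}. We put $m=\dim M$ and
$n=\dim B\ge1$. The results on bundles assume
\begin{equation}\label{eq:range}
 m\ \ge\ \max\{3n+7,\ 4n+4\}.
\end{equation}
For smooth $B$, let $\IP(TB)$ be the closed $(2n-1)$-manifold of tangent lines.
Let $\bfWh(F)$ be the non-connective $\CAT$ Whitehead spectrum of $F$, and let
$\calc(F)$ be the stable $\CAT$ concordance space. Thus
\[
\pi_j\bfWh(F)=
\begin{cases}
\widetilde K_j(\IZ\pi_1F)& j\le 0,\\
\Wh(\pi_1F)& j=1,\\
\pi_{j-2}\calc(F)& j\ge 2.
\end{cases}
\]

\subsection{Two special cases}

The following statements show the form of the answer. In both, $M$ is a closed
connected smooth manifold and $p\colon M\to B$ is $\pi_1$-surjective.

\begin{theorem}[Hyperbolic base group]\label{the:hyp}
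Let $B$ be a closed smooth aspherical manifold with hyperbolic fundamental
group, and assume~\eqref{eq:range}. Then $p$ is homotopic to the projection of a
$\CAT$ fiber bundle if and only if its homotopy fiber is homotopy finite, the
tight torsion $N\tau(p)$ of~\cite{FLS18} vanishes, and one further class $o(p)$,
in the $n$-th twisted homology group of $\IP(TB)$, vanishes.
\end{theorem}

\begin{theorem}[Surfaces]\label{the:surf}
Let $B$ be a closed orientable surface of positive genus and let $m\ge 13$.
Suppose that $\pi_1(M)$ is torsionfree and satisfies FJC, and that the homotopy
fiber $F$ of $p$ is finitely dominated. Then there is a single complete
obstruction to deforming $p$ to the projection of a $\CAT$ fiber bundle. It lies
in a quotient of $\pi_0\calc(F)$.
\end{theorem}

\subsection{The main results}

The first result needs no stable range.

\begin{theorem}[MAF rigidity]\label{the:rig}
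Let $B$ be a closed aspherical PL manifold whose fundamental group satisfies
FJC. Let $M$ be a closed $\CAT$ manifold of dimension $m\ge5$, and let
$p_0,p_1\colon M\to B$ be homotopic MAFs. Then there is a $\CAT$ automorphism
$h$ of $M$, homotopic to the identity, such that $p_0$ and $p_1\circ h$ are
homotopic through MAFs.

In particular, the MAF Rigidity Conjecture holds for $B$ and total spaces of
dimension at least five: MAFs $p\colon M\to B$ and $q\colon N\to B$ are
controlled homeomorphic if and only if $q\circ g\simeq p$ for some homeomorphism
$g\colon M\to N$.
\end{theorem}

The second result needs no asphericity.

\begin{theorem}[From approximate fibrations to bundles]\label{the:bun}
Let $q\colon M\to B$ be a MAF between closed connected smooth manifolds. Assume
that its homotopy fiber is connected, with fundamental group $\Gamma$, and
that~\eqref{eq:range} holds. There are a parametrized spectrum $\bfW_q$ over
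$\IP(TB)$ and a class
\[
 o(q)\in H_n\bigl(\IP(TB);\bfW_q\bigr)
\]
with the following properties.
\begin{enumerate}[(i)]
\item A homotopy through MAFs, or a $\CAT$ automorphism of $M$, induces an
isomorphism of these groups which respects the classes.
\item The map $q$ is homotopic through MAFs to the projection of a $\CAT$ fiber
bundle if and only if $o(q)=0$.
\item Suppose that over an open ball in $B$ the map $q$ is controlled $\CAT$
isomorphic to a projection $F\times\IR^n\to\IR^n$. Then every fiber of $\bfW_q$
is equivalent to $\bfWh(F)$. The supposition holds if
$\widetilde K_j(\IZ\Gamma)=0$ for $1-n\le j\le 0$. When it fails, $o(q)\neq0$.
\end{enumerate}
\end{theorem}

In case (iii) the obstruction group is therefore built from subquotients of the
groups $H_s(\IP(TB);\pi_{n-s}\bfWh(F))$ for $0\le s\le 2n-1$, with local
coefficients. For $B=S^1$ only $\Wh(\Gamma)$ and $\widetilde K_0(\IZ\Gamma)$
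occur, as in Farrell's theorem.

In the situation of Theorem~\ref{the:rig}, if $p$ is homotopic to a MAF $q$, we
put $o(p)=o(q)$. By Theorems~\ref{the:rig} and~\ref{the:bun}(i), the group
together with this element depends, up to isomorphism, only on the homotopy
class of $p$.

\begin{theorem}[Fibering Theorem]\label{the:fib}
Let $B$ be a closed smooth aspherical manifold whose fundamental group satisfies
FJC. Let $M$ be a closed connected smooth manifold, and
assume~\eqref{eq:range}. A $\pi_1$-surjective map $p\colon M\to B$ is homotopic
to the projection of a $\CAT$ fiber bundle if and only if the following
conditions hold, each being defined once the previous ones are satisfied.
\begin{enumerate}[(i)]
\item The homotopy fiber of $p$ is homotopy finite.
\item The tight torsion $N\tau(p)$ and the Tate cohomology classes $\kappa_i$
of~\cite{FLS18} vanish.
\item The class $o(p)$ vanishes.
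\end{enumerate}
\end{theorem}

\begin{addendum}[Uniqueness]\label{add:uni}
If these conditions hold, the isomorphism classes of $\CAT$ bundles $M\to B$
with projection homotopic to $p$ form a quotient of a torsor under
$H_{n+1}(\IP(TB);\bfW_q)$. In particular the bundle is unique if this group is
zero.
\end{addendum}

The $\kappa_i$ vanish automatically when the cyclic subgroups of $\pi_1(B)$ are
orientable in the sense of~\cite{FLS18}. Condition (iii) is not automatic: it
fails for the maps to the $2$-torus constructed in~\cite[Section~12]{FLS18}.
Surjectivity on $\pi_1$ is harmless, since a bundle projection with connected
total space lifts to a $\pi_1$-surjective one over a finite cover of $B$.

\subsection{Earlier work}

Necessary conditions for fibering over a general base were found
in~\cite{FLS10}. Steimle~\cite{St} solved the stable problem, in which $M$ may
be multiplied by a disk and the fibers acquire a boundary. Block bundles are
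treated by surgery in~\cite{Cas,Q70,BLR}. Approximate fibrations which cannot be
approximated by bundles go back to Husch~\cite{Hus} and Ferry~\cite{Fe}.

The work closest to Theorem~\ref{the:bun} is that of
Hughes-Taylor-Williams~\cite{HTW90}, who turn the question into a lifting
problem over $B$, and that of Weiss-Williams~\cite{WW88}, who describe the
difference between bundles and block bundles in the stable range. These lead to
successive obstructions which depend on choices of block structures and partial
lifts. We show that the whole lifting problem, lower $K$-theory included, is
governed by one class that involves no choices. Theorem~\ref{the:rig} removes
the remaining choice, that of the MAF.

Several ideas are borrowed. Our spectrum is an unbased form of the first
derivative in~\cite{WW88,We}. Testing a desuspension along all lines at once is
modelled on the equivariant Euler classes of vector bundles~\cite{Cr}, and the
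Euler class of an unbased space is that of Klein-Williams~\cite{KlW}.
Section~\ref{sec:curve} is a variant of the Anderson-Hsiang
delooping~\cite{AH}. Section~\ref{sec:ass} uses descent in the style of
Carlsson-Pedersen~\cite{CP}, together with Yu's device of product
coefficients~\cite{Yu}. If the involution is ignored, the splitting obtained
there is due to Bartels~\cite{Ba} and L\"uck-Steimle~\cite{LS}. The last two
steps of Section~\ref{sec:rig} adapt~\cite[Section~6]{FLS18}.

\subsection{Scope}

The bound~\eqref{eq:range} and the smoothness of $M$ in the case $\CAT=\Top$ are
needed only for Igusa's stability theorem. Any improvement of that theorem
improves the bound. The class $o(q)$ is defined geometrically, and we do not
give a chain-level formula for it. We say nothing about total spaces of
dimension four.

\tableofcontents

\section{Organization of the proofs}\label{sec:org}

Here we state the local result behind Theorem~\ref{the:bun}. We then deduce the
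theorems of the introduction from it and from Theorem~\ref{the:rig}. We work in
the $\infty$-categories of spaces and spectra, so that fibers, limits and
colimits are the homotopy invariant ones.

\subsection{Spaces of approximate fibrations}

A proper map $N\to Y$ is an \emph{approximate fibration} if every homotopy
lifting problem for it can be solved up to an arbitrarily small error in $Y$.
For non-compact $Y$, smallness is measured by open covers. A MAF is an
approximate fibration between manifolds without boundary.

Fix $d\ge5$. Following~\cite{HTW90}, let $\MAF(Y)$ be the space of MAFs $N\to Y$
with connected homotopy fiber, where $N$ is a $\CAT$ manifold of dimension
$d+\dim Y$. A $k$-simplex is a $\CAT$ bundle over $\Delta^k$ with a fiberwise
approximate fibration to $Y\times\Delta^k$. For closed $Y$, a path in $\MAF(Y)$
amounts to a $\CAT$ isomorphism of total spaces followed by a homotopy through
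MAFs.

For a finite-dimensional inner product space $V$ put $\calm(V)=\MAF(V)$. This is
a functor on the topological category of such spaces and linear isometric
embeddings. An embedding acts by taking the product with the orthogonal
complement of its image. The space $\calm(0)$ classifies $\CAT$ bundles of
closed connected $d$-manifolds. The space of \emph{product structures} on
$x\in\calm(V)$ is
\[
 \Lambda(x)=\fib_x\bigl(\calm(0)\to\calm(V)\bigr).
\]

\subsection{The Local Theorem}

In Section~\ref{sec:obs} we attach to $x\in\calm(V)$ and a line $\ell\subset V$
a spectrum $\bfE(x,\ell)$ and a map $e(x,\ell)\colon\IS\to\bfE(x,\ell)$. We
write $Q(x,\ell)$ for the space of nullhomotopies of $e(x,\ell)$. We also
construct a map
\[
 \eta_x\colon\Lambda(x)\longrightarrow\Sect\bigl(\IP(V);Q(x,-)\bigr)
\]
to the space of sections over the projective space of $V$. All of this is
natural for isometric isomorphisms of $V$ and for paths in $\calm(V)$.

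\begin{theorem}[Local Theorem]\label{the:loc}
Let $x\in\calm(V)$.
\begin{enumerate}[(i)]
\item The map $\eta_x$ is surjective on $\pi_0$.
\item If the total space of $x$ is smoothable and $d\ge\max\{2n+7,3n+4\}$, then
every homotopy fiber of $\eta_x$ is $n$-connected.
\item If $x=F\times V$, then $\bfE(x,\ell)\simeq\Sigma^{\dim V-1}\bfWh(F)$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{the:bun}}\label{sub:bun}

Put $d=m-n$. Restricting $q$ over small balls gives a section
$b\mapsto dq(b)\in\calm(T_bB)$, the \emph{differential} of $q$. The spectra
$\bfE(dq(b),\ell)$ form a parametrized spectrum $\bfE_q$ over $\IP(TB)$, and the
maps $e(dq(b),\ell)$ form a section of it. Let $o(q)$ be the homotopy class of
this section. Let $\xi$ be the tangent bundle of $\IP(TB)$ and put
$\bfW_q=\Sigma^{n-\xi}\bfE_q$. Poincar\'e duality gives
\[
 \pi_j\Sect(\IP(TB);\bfE_q)\cong H_{n+j}(\IP(TB);\bfW_q).
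\]
Assertion (i) follows from naturality.

By Theorem~\ref{the:htw}(i) below, the fiber over $q$ of the forgetful map
$\map(B,\calm(0))\to\MAF(B)$ is $\Sect(B;\Lambda(dq))$. The maps $\eta$ induce
\begin{equation}\label{eq:glob}
 \Sect\bigl(B;\Lambda(dq)\bigr)\longrightarrow\Sect\bigl(\IP(TB);Q\bigr).
\end{equation}
Its fibers are section spaces of fibrations over $B$ with $n$-connected fibers,
by Theorem~\ref{the:loc}(ii). As $\dim B=n$, the map~\eqref{eq:glob} is
bijective on $\pi_0$. Its target is the space of nullhomotopies of the section
representing $o(q)$. This proves (ii).

The first claim of (iii) is Theorem~\ref{the:loc}(iii), since $\xi$ has rank
$2n-1$. For the second, apply Theorem~\ref{the:quinn}(i) successively with
$Y=\IR^{r}$ for $r=n-1,\dots,0$. The obstructions lie in
$\widetilde K_{-r}(\IZ\Gamma)$. The third claim follows from (ii).\qed

\subsection{Proof of Theorem~\ref{the:fib} and Addendum~\ref{add:uni}}

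For a map satisfying (i), condition (ii) is equivalent to its being homotopic to
a MAF, by~\cite[Sections~1.6 and~7]{FLS18}. This is stated there for
non-positively curved $B$. However, curvature is used only to obtain FJC and the
MAF Rigidity Conjecture for the manifolds $B\times T^i$. Since FJC passes to
$\pi_1(B)\times\IZ^i$, Theorem~\ref{the:rig} supplies what is needed.

Suppose that $p$ is homotopic to a bundle projection. Then (i) and (ii) hold,
and we may use this projection to compute $o(p)$, which is therefore zero.
Conversely, (i) and (ii) give a MAF $q\simeq p$. By (iii) and
Theorem~\ref{the:bun}, it is homotopic to a bundle projection.

By Theorem~\ref{the:rig}, all bundle projections homotopic to $p$ lie in the
component of $q$ in $\MAF(B)$. Conversely, every bundle in this component is
isomorphic to one with projection homotopic to $p$. So the set in the addendum
is the quotient of $\pi_0\Sect(B;\Lambda(dq))$ by $\pi_1(\MAF(B),q)$.
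By~\eqref{eq:glob}, this $\pi_0$ is a torsor under
$H_{n+1}(\IP(TB);\bfW_q)$.\qed

\subsection{Proof of Theorems~\ref{the:hyp} and~\ref{the:surf}}

Torsionfree hyperbolic groups and $\IZ^2$ satisfy FJC and have orientable cyclic
subgroups~\cite[Sections~2 and~8]{FLS18}. So the $\kappa_i$ vanish in both
cases, and Theorem~\ref{the:hyp} follows from Theorem~\ref{the:fib}.

In Theorem~\ref{the:surf}, FJC implies that $\Wh$ and $\widetilde K_j$, $j\le0$,
vanish for $\pi_1(M)$ and its subgroups. Hence $F$ is homotopy finite,
$N\tau(p)=0$, and the fibers of $\bfW_q$ are $1$-connected and equivalent to
$\bfWh(F)$. Thus $H_2(\IP(TB);\bfW_q)$ is a group of coinvariants of
$\pi_2\bfWh(F)=\pi_0\calc(F)$.\qed

\medskip
It remains to prove Theorem~\ref{the:loc}, which occupies
Sections~\ref{sec:obs}--\ref{sec:loc}, and Theorem~\ref{the:rig}, which occupies
Sections~\ref{sec:ass} and~\ref{sec:rig}.

\section{Brief review of controlled topology}\label{sec:rev}

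This section collects the geometric results that we quote.

\subsection{Classification of approximate fibrations}

\begin{theorem}[\cite{Ch,Hu,HTW90,HTW93}]\label{the:htw}
Assume that all total spaces have dimension at least five.
\begin{enumerate}[(i)]
\item For a smooth manifold $Y$, the differential
$\MAF(Y)\to\Sect(Y;\calm(T_yY))$ is an equivalence. It is compatible with
restriction to open subsets and with products with $\IR$. It sends a bundle with
fibers $F_y$ to the section $y\mapsto F_y\times T_yY$.
\item For a closed manifold $F$, the component of $F\times V$ in $\calm(V)$ is,
naturally in $V$, the classifying space of the group $\CAT^b(F\times V)$ of
bounded automorphisms.
\item Two MAFs joined by a path in $\MAF(Y)$ are related by $\CAT$ isomorphisms
which commute with the maps to $Y$ up to arbitrarily small error. A MAF
sufficiently close to a given one is joined to it by a small homotopy through
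MAFs.
\item Suppose that a map is sufficiently close to a MAF, and is an approximate
fibration over a neighborhood of a closed set $Z\subset Y$. Then it can be moved
to a MAF by a small homotopy which is stationary over $Z$.
\end{enumerate}
\end{theorem}

The cited papers treat $\CAT=\Top$. The smooth versions follow from smoothing
theory~\cite[Essays~II and~V]{KS}. Indeed, the fiber of the forgetful map from
smooth to topological MAFs is the space of smoothings of the total space. This
is the space of lifts of its tangent microbundle, so it is local over $Y$.
Moreover, concordances of smoothings are realized by arbitrarily small
isotopies.

\subsection{Ends and thin $h$-cobordisms}

Let $X\to Y\times\IR$ be a MAF with $\dim X\ge6$. Its space of \emph{splittings}
is
\[
 \Spl(X)=\fib_X\bigl(\MAF(Y)\to\MAF(Y\times\IR)\bigr).
\]
By Theorem~\ref{the:htw}(iii), a splitting provides a MAF $\Sigma\to Y$ and
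isomorphisms $\Sigma\times\IR\to X$ with arbitrarily fine control. We call the
image of any $\Sigma\times\{t\}$ a \emph{hypersurface} of the splitting.

For $j\le1$ let $\IH_j(Y)$ be Quinn's locally finite homology of $Y$ with
coefficients in the Whitehead spectra of the homotopy fibers. In view of
Theorem~\ref{the:htw}, Quinn's End Theorem and Thin $h$-Cobordism Theorem say
the following about splittings, in both categories.

\begin{theorem}[{\cite{Q79}, \cite[1.1 and 1.2]{Q82}}]\label{the:quinn}
\begin{enumerate}[(i)]
\item The space $\Spl(X)$ is non-empty if and only if the end obstruction in
$\IH_0(Y)$ vanishes. For closed $Y$, this obstruction assembles to Siebenmann's
end obstruction.
\item Given splittings $y,y'$, place a hypersurface of $y$ below one of $y'$.
The region between them is a thin $h$-cobordism over $Y$. Its controlled torsion
$\tau(y,y')\in\IH_1(Y)$ makes $\pi_0\Spl(X)$, if non-empty, a torsor under
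$\IH_1(Y)$.
\item The controlled torsion commutes with restriction to open subsets. For
closed $Y$ it assembles to the Whitehead torsion. If it vanishes, the region has
a product structure whose lines have small images in $Y$.
\end{enumerate}
\end{theorem}

We also use the following consequence of~\cite{LS}; see~\cite[Sections~3
and~6.1]{FLS18}. It applies in particular to tori.

\begin{theorem}\label{the:inj}
Let $Y$ be a closed aspherical PL manifold whose fundamental group satisfies
FJC. Consider a MAF over $Y$ or $Y\times\IR$ with connected homotopy fiber, and
let $G$ be the fundamental group of its total space. Then the assembly maps
$\IH_0(Y)\to\widetilde K_0(\IZ G)$ and $\IH_1(Y)\to\Wh(G)$ are injective. The
image of the second is the image in $\Wh(G)$ of the corresponding assembly map
for $K_1(\IZ G)$.
\end{theorem}

\subsection{Concordances}

Let $F$ be a closed connected $\CAT$ manifold of dimension $d\ge5$. Let $P_k(F)$
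be the fiber of $\calm(\IR^k)\to\calm(\IR^{k+1})$ over $F\times\IR^{k+1}$, based
at $F\times\IR^k$. By Theorem~\ref{the:htw}(ii), its base component is that of
$\CAT^b(F\times\IR^{k+1})/\CAT^b(F\times\IR^k)$. Rotating the last two
coordinates of $\IR^{k+2}$ gives maps $P_k(F)\to\Omega P_{k+1}(F)$. The
resulting spectrum is the first derivative of~\cite{WW88,We}; see
also~\cite{ME}. Let $C(-)$ denote the $\CAT$ concordance space.

\begin{theorem}[\cite{AH,WW88,WJR,Ig,BuL}]\label{the:ww}
\begin{enumerate}[(i)]
\item This spectrum is $\Sigma^{-1}\bfWh(F)$.
\item There are equivalences $\Omega^{k+1}P_k(F)\simeq C(F\times I^k)$ under
which the structure maps become the stabilization maps
$C(F\times I^k)\to C(F\times I^{k+1})$.
\item These stabilization maps are $n$-connected if $F$ is smoothable and
$d\ge\max\{2n+7,3n+4\}$.
\end{enumerate}
\end{theorem}

\section{The fibering obstruction}\label{sec:obs}

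The constructions of this section use nothing but the functoriality of $\calm$.

\subsection{Suspending a splitting}

For $x\in\calm(V)$ and a line $\ell\subset V$, the space of \emph{splittings of
$x$ along $\ell$} is
\[
 P(x,\ell)=\fib_x\bigl(\calm(\ell^\perp)\to\calm(V)\bigr).
\]
These spaces form a fibration over $\IP(V)$, and a product structure on $x$
gives a section of it.

Write $x^+=x\times\IR\in\calm(V\oplus\IR)$, and denote the new line by $\IR$.
The space $P(x^+,\IR)$ contains the \emph{tautological} splitting, given by $x$
itself.

Let $D(\ell)$ and $S(\ell)$ be the unit disk and unit sphere of $\ell$. For
$v=tu\in D(\ell)$, with $u$ a unit vector, let $\ell_v\subset V\oplus\IR$ be the
line spanned by $(\sqrt{1-t^2}\,u,\,t)$. This does not depend on the choice of
$u$. We have $\ell_0=\ell$, and $\ell_v=\IR$ for $v\in S(\ell)$. The map
$(\ell,v)\mapsto\ell_v$ identifies $\IP(V\oplus\IR)$, based at $\IR$, with the
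Thom space of the tautological line bundle over $\IP(V)$.

Let $P^+(x,\ell)$ be the space of sections of $v\mapsto P(x^+,\ell_v)$ over
$D(\ell)$ which are tautological on $S(\ell)$. The orthogonal complement of
$\ell_v$ contains that of $\ell$ in $V$, and it equals $V$ for $v\in S(\ell)$.
So a splitting of $x$ along $\ell$ induces a splitting of $x^+$ along each
$\ell_v$, which for $v\in S(\ell)$ is canonically the tautological one. This
defines
\[
 \sigma\colon P(x,\ell)\longrightarrow P^+(x,\ell).
\]

Transporting the tautological splitting from the ends of $D(\ell)$ to its center
gives a map $s\colon S(\ell)\to P(x^+,\ell)$. Then $P^+(x,\ell)$ is the space of
extensions of $s$ over $D(\ell)$, that is, the space of paths between the two
values $s_+$ and $s_-$ of $s$. The map $\sigma$ is adjoint to a map from the
join
\begin{equation}\label{eq:join}
 P(x,\ell)*S(\ell)\longrightarrow P(x^+,\ell)
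\end{equation}
which extends $s$. All of this makes sense when $P(x,\ell)$ is empty.

\subsection{The spectrum and the class}

For a space $Z$ put $\bfS(Z)=\cofib(\Sigma^\infty_+Z\to\IS)$. This is a spectrum
under $\IS$. The functor $\bfS$ from spaces to spectra under $\IS$ preserves
colimits and takes a point to $0$. Its right adjoint $\Null$ therefore takes
$\IS\to\bfE$ to its space of nullhomotopies. There is a natural equivalence
$\bfS(Z*S(\ell))\simeq\Sigma^\ell\bfS(Z)$. Under it the inclusion of $S(\ell)$
induces the $\ell$-suspension of $\IS\to\bfS(Z)$. Hence~\eqref{eq:join} gives a
map $\bfS(P(x,\ell))\to\Sigma^{-\ell}\bfS(P(x^+,\ell))$.

\begin{definition}
Put
\[
 \bfE(x,\ell)=\colim_k\ \Sigma^{-k\ell}\,\bfS\bigl(P(x\times\IR^k,\ell)\bigr).
\]
Let $e(x,\ell)$ be the composite $\IS\to\bfS(P(x,\ell))\to\bfE(x,\ell)$, and put
$Q(x,\ell)=\Null(e(x,\ell))$. Let $\iota\colon P(x,\ell)\to Q(x,\ell)$ be the
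adjoint of $\bfS(P(x,\ell))\to\bfE(x,\ell)$. Finally, $\eta_x$ is the composite
\[
 \Lambda(x)\to\Sect(\IP(V);P(x,-))\xrightarrow{\ \iota\ }\Sect(\IP(V);Q(x,-)).
\]
\end{definition}

Let $Q^+(x,\ell)$ be the space of sections of $v\mapsto Q(x^+,\ell_v)$ over
$D(\ell)$ whose boundary values are the image of the tautological splitting.
Equivalently, it is the space of extensions of $\iota\circ s$ over $D(\ell)$.

\begin{lemma}\label{lem:shift}
There is a natural equivalence $Q(x,\ell)\simeq Q^+(x,\ell)$, together with a
natural homotopy making the following square commute.
\[
\xymatrix{P(x,\ell)\ar[r]^-\sigma\ar[d]_\iota&P^+(x,\ell)\ar[d]^\iota\\
Q(x,\ell)\ar[r]^-\simeq&Q^+(x,\ell)}
\]
\end{lemma}

\begin{proof}
Dropping the first term of the colimit gives
$\bfE(x^+,\ell)\simeq\Sigma^\ell\bfE(x,\ell)$. Under this equivalence the
composite
\[
 \Sigma^\ell\bfS(P(x,\ell))\simeq\bfS\bigl(P(x,\ell)*S(\ell)\bigr)
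 \to\bfS(P(x^+,\ell))\to\bfE(x^+,\ell)
\]
is the $\ell$-suspension of the adjoint of $\iota$. Restricting to $S(\ell)$, we
see that $\iota\circ s$ is adjoint to $\Sigma^\ell e(x,\ell)$. Since
$\bfS(D(\ell))=0$, an extension of $\iota\circ s$ over $D(\ell)$ is the same as
a nullhomotopy of $\Sigma^\ell e(x,\ell)$. This is the equivalence. The
description of the displayed composite is the commutativity of the square.
\end{proof}

\begin{lemma}[Inductive step]\label{lem:ind}
Let $V=V'\oplus\IR$ and $x\in\calm(V)$. Evaluation at the line $\IR$ gives a
commutative square
\[
\xymatrix{\Lambda(x)\ar[r]^-{\eta_x}\ar[d]&\Sect(\IP(V);Q(x,-))\ar[d]\\
P(x,\IR)\ar[r]^-\iota&Q(x,\IR).}
\]
Let a point of $P(x,\IR)$ be given by $x'\in\calm(V')$. Then the induced map of
vertical fibers, over this point and its image, is $\eta_{x'}$.
\end{lemma}

\begin{proof}
Use the given point to identify $x$ with $(x')^+$. The left fiber is then
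$\Lambda(x')$. By the description of $\IP(V)$ as a Thom space, the right fiber
is $\Sect(\IP(V');Q^+(x',-))$. A product structure on $x'$ is sent to the
section whose value at $\ell$ is $\iota\sigma$ of the induced splitting of $x'$
along $\ell$. Now apply Lemma~\ref{lem:shift}.
\end{proof}

\begin{lemma}[The based case]\label{lem:based}
Choose a unit vector in $\ell$ and a point $y\in P(x,\ell)$, assuming there is
one. Then the spaces $P_k=P(x\times\IR^k,\ell)$ are based, and $\sigma$ gives
based maps $P_k\to\Omega P_{k+1}$. The spectrum $\bfE(x,\ell)$ is the suspension
of the associated spectrum, and $\iota$ is the canonical map
$P_0\to\colim_k\Omega^kP_k$.
\end{lemma}

\begin{proof}
The path $\sigma(y)$ identifies $P^+(x,\ell)$ with $\Omega P_1$, based at the
midpoint of this path. Continue inductively. For a based space $Z$ we have
$\bfS(Z)\simeq\Sigma\Sigma^\infty Z$ and
$\Null\bfS(Z)\simeq\Omega^\infty\Sigma^\infty Z$. Collapsing the interval
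$\{y\}*S(\ell)$ turns the join in~\eqref{eq:join} into the reduced suspension.
The claims follow by passing to the colimit.
\end{proof}

If $x=F\times V$, $\dim V=r+1$, and $y$ is the product splitting, then
$P_k=P_{r+k}(F)$. The structure maps are the rotation maps of
Theorem~\ref{the:ww}.

\section{Splitting along a closed curve}\label{sec:curve}

Theorem~\ref{the:ww} describes $\sigma$ only near product splittings. The
induction of Lemma~\ref{lem:ind} also passes through MAFs which are not
products, and for these we need the following result. Square brackets denote
free homotopy classes.

\begin{proposition}\label{pro:curve}
Let $x\in\calm(A\oplus\ell)$ and $k=\dim A$. Then
\[
 \sigma_*\colon[T^k,P(x,\ell)]\longrightarrow[T^k,P^+(x,\ell)]
\]
is bijective. In particular, $P(x,\ell)$ is empty if and only if $P^+(x,\ell)$
is empty.
\end{proposition}

\subsection{The construction}

Abbreviate $P=P(x,\ell)$ and $P^+=P^+(x,\ell)$. Identify $\ell$ with $\IR$, and
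let $T$ be the quotient of $A$ by a lattice. By Theorem~\ref{the:htw}(i) there
is a MAF $N\to T\times\IR$ with constant differential $x$, and
$\Spl(N)\simeq\map(T,P)$. Put $G=\pi_1(N)$, and consider
\[
 X=N\times\IR\longrightarrow T\times\IR^2 .
\]
We use coordinates $(a,b)$ on $\IR^2$, with $a$ coming from $N$.

Let $C\subset\IR^2$ be a smooth convex closed curve made of the two segments
$[-2,2]\times\{\pm1\}$, a left cap and a right cap. Choose a tubular
neighborhood $C\times\IR$ by normal lines which contains the whole exterior of
$C$. Let $\Spl_C$ be the space of splittings of the restriction of $X$ over
$T\times C\times\IR$. If $\nu_c$ is the normal line of $C$ at $c$, then
Theorem~\ref{the:htw}(i) gives
\begin{equation}\label{eq:splC}
 \Spl_C\simeq\Sect\bigl(C;\ \map(T,P(x^+,\nu_c))\bigr).
\end{equation}
On the segments $\nu_c$ is vertical. Along each cap it runs through the lines
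$\ell_v$. So two maps $\gamma,\delta\colon T\to P^+$ determine a point
$\langle\gamma,\delta\rangle\in\Spl_C$. It is given by $\gamma$ on the left cap,
by $\delta$ on the right cap, and by the tautological splitting on the segments.

A hypersurface $\Sigma$ of a point of $\Spl_C$ bounds a compact manifold
$K\subset X$. The complement of $K$ is an open collar on $\Sigma$. Hence the
inclusion $K\to X$ is a homotopy equivalence.

\subsection{Existence of a splitting}

\begin{lemma}\label{lem:nonempty}
If $P^+$ is non-empty, then so is $P$.
\end{lemma}

\begin{proof}
Take a constant map $\gamma\colon T\to P^+$, and let $\Sigma$ be a finely
controlled hypersurface of $\langle\gamma,\gamma\rangle$ lying close to
$T\times C$. Over the interior of the upper segment this splitting is the
tautological one. By Theorem~\ref{the:quinn}, the region between $\Sigma$ and
$N\times\{1/2\}$ is a thin product over $|a|\le1$. Slide $\Sigma$ along the
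product lines, using a cutoff function. Do the same over the lower segment.
After this isotopy, the part of $K$ over $|a|\le1/4$ is the product of the
corresponding part of $N$ with $[-1/2,1/2]$.

Choose a closed bicollared hypersurface $N_0\subset N$ over $|a|<1/4$ which
separates the two ends, and write $N=N_-\cup_{N_0}N_+$. Put $X_\pm=N_\pm\times\IR$
and $K_\pm=K\cap X_\pm$. The inclusion $K_-\cap K_+\to X_-\cap X_+$ is a
homotopy equivalence. So the Mayer-Vietoris sequence with coefficients in
$\IZ G$ gives
\[
 H_*(X_-,K_-)\oplus H_*(X_+,K_+)\cong H_*(X,K)=0 .
\]
The $\IZ G$-chain complex of $N_+$ is therefore equivalent to that of the
compact manifold $K_+$. Its class in $\widetilde K_0(\IZ G)$, which is
Siebenmann's obstruction for the positive end of $N$, is zero. By
Theorems~\ref{the:inj} and~\ref{the:quinn}(i), the space
$\Spl(N)\simeq\map(T,P)$ is non-empty.
\end{proof}

\subsection{Comparing splittings}

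Now assume that $P$ is non-empty. Fix $y\colon T\to P$, with hypersurface
$F\subset N$. For a point of $\Spl_C$, let $\omega\in\Wh(G)$ be the Whitehead
torsion of the homotopy equivalence $F\to X\simeq K$. Using
Theorem~\ref{the:inj}, we regard $\IH_1(T)$ as a subgroup of $\Wh(G)$.

\begin{lemma}\label{lem:omega}
\begin{enumerate}[(i)]
\item The torsion $\omega$ depends only on the component in $\Spl_C$, and any
two of its values differ by an element of $\IH_1(T)$.
\item Two points of the form $\langle\gamma,\delta\rangle$ lie in the same
component if they have the same $\omega$.
\item For $y'\colon T\to P$ we have
$\omega\langle\sigma y,\sigma y'\rangle=\tau(y,y')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $X$ is defined over the whole plane, the coefficient system on $T\times C$
is pulled back from $T$. So there is a projection
$\IH_1(T\times C)\to\IH_1(T)$. Suppose that $\Sigma'$ lies outside $\Sigma$.
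Then $\omega(\Sigma')-\omega(\Sigma)$ is the torsion, in $\Wh(G)$, of the region
between them. This is the image of its controlled torsion under the projection.
Assertion (i) follows from Theorem~\ref{the:quinn}(ii).

Let $J\subset C$ be the open upper segment. Two points as in (ii) have the same
restriction over $T\times J$. Their controlled torsion therefore lies in the
kernel of $\IH_1(T\times C)\to\IH_1(T\times J)$. This kernel is the image of
$\IH_1(T\times(C\setminus J))\cong\IH_1(T)$, and the projection is injective on
it. This proves (ii).

For (iii), let $F'$ be a hypersurface of $y'$. The two splittings give finely
controlled isomorphisms $F\times\IR\to N$ and $F'\times\IR\to N$, and hence two
product control maps on $N$ close to the given one. Use the first over
$a\le-1/2$ and the second over $a\ge1/2$, and interpolate in between. By
Theorem~\ref{the:htw}(iii) and (iv), we may thus deform the control map slightly
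through MAFs until $N$ is exactly $F\times(-\infty,-1)$ over $a<-1$ and exactly
$F'\times(1,\infty)$ over $a>1$. The hypersurfaces have not changed. So by
Theorem~\ref{the:quinn}(ii), these two product structures represent the
components of $y$ and $y'$.

The preimage of $T\times C$ in $X$ is now a submanifold, and $X$ is exactly a
product near it. We read off the corresponding section in~\eqref{eq:splC}. On
the segments it is tautological. At a point $c$ of the left cap it is the
splitting of $F\times\IR^2$ given by $F\times T_cC$, which is the definition of
$\sigma y$. On the right cap it is $\sigma y'$, for the same reason. So this
preimage is a hypersurface of $\langle\sigma y,\sigma y'\rangle$.

Let $W$ be the part of $N$ over $[-2,2]$. Then $K$ is $W\times[-1,1]$ with
$F\times D^2$ and $F'\times D^2$ attached along $F\times[-1,1]$ and
$F'\times[-1,1]$. Hence $\omega=\tau(W,F)=\tau(y,y')$.
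\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:curve}]
By Lemma~\ref{lem:nonempty} we may assume that $P$ is non-empty.

\emph{Injectivity.} If $\sigma y'\simeq\sigma y''$, then
$\tau(y,y')=\tau(y,y'')$ by Lemma~\ref{lem:omega}(i) and (iii). So
$y'\simeq y''$ by Theorem~\ref{the:quinn}(ii). This argument applies to every
$x$.

\emph{The fundamental groups of $Z=\map(T,P(x^+,\ell))$ are abelian.} Apply
injectivity to $x^+$ and the torus $T\times S^1$. It shows that a loop in $Z$
whose image in $\map(T,P^+(x^+,\ell))$ is nullhomotopic is itself freely
nullhomotopic, hence trivial. So $\pi_1Z$ embeds into a fundamental group of
$\map(T,P^+(x^+,\ell))$. That group is abelian, because $P^+(x^+,\ell)$ is a
non-empty path space and so is equivalent to a loop space.

\emph{Surjectivity.} Let $\delta\colon T\to P^+$. Since
$\omega\langle\sigma y,\sigma y\rangle=0$, the element
$\omega\langle\sigma y,\delta\rangle$ lies in $\IH_1(T)$. Choose $y'$ such that
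$\tau(y,y')$ is this element. By Lemma~\ref{lem:omega}, the points
$\langle\sigma y,\delta\rangle$ and $\langle\sigma y,\sigma y'\rangle$ lie in
the same component of $\Spl_C$.

The splitting $y$ identifies $X$ with $F\times\IR^2$. Rotations of the plane
therefore trivialize the fibration in~\eqref{eq:splC}, and in this
trivialization $\langle\sigma y,\sigma y\rangle$ is a constant section. It
follows that the loops $\delta\cdot(\sigma y)^{-1}$ and
$\sigma y'\cdot(\sigma y)^{-1}$ in $Z$ are freely homotopic. Since $\pi_1Z$ is
abelian, they are homotopic as based loops. Hence $\delta\simeq\sigma y'$.
\end{proof}

\begin{corollary}\label{cor:pi}
The map $\sigma\colon P(x,\ell)\to P^+(x,\ell)$ is bijective on $\pi_i$ for
$i\le\dim\ell^\perp$, at every base point.
\end{corollary}

\begin{proof}
We may assume that both spaces are non-empty. Then $P^+$ is equivalent to a loop
space. Since $T^i$ is a retract of $T^k$, the map $\sigma$ is bijective on
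$[T^i,-]$ for all $i\le k$. This settles $i=0$.

For $i\ge1$, let $c\colon T^i\to S^i$ collapse the $(i-1)$-skeleton. The top
cell of $T^i$ splits off after one suspension. Hence, in any space,
$\alpha\circ c$ is nullhomotopic only if $\alpha$ is. In a loop space, $c^*$ is
moreover injective. The first fact shows that $\pi_i\sigma$ is injective.

We prove surjectivity by induction on $i$. Given $\beta\in\pi_iP^+$, choose
$g\colon T^i\to P$ with $\sigma g\simeq\beta c$. The restriction of $g$ to the
$(i-1)$-skeleton lifts to the homotopy fiber of $\sigma$. By induction this
fiber is $(i-2)$-connected. Its map to $P$ is trivial on $\pi_{i-1}$, by
injectivity. So the restriction of $g$ is nullhomotopic, and $g\simeq\alpha c$
for some $\alpha\in\pi_iP$. The second fact gives $\sigma_*\alpha=\beta$.
\end{proof}

\section{Proof of the Local Theorem~\ref{the:loc}}\label{sec:loc}

\begin{lemma}\label{lem:iota}
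\begin{enumerate}[(i)]
\item For all $x$ and $\ell$, the map $\iota\colon P(x,\ell)\to Q(x,\ell)$ is
bijective on $\pi_0$.
\item Let $x=F\times V$, with $F$ smoothable and $d\ge\max\{2n+7,3n+4\}$. Then
the homotopy fiber of $\iota$ through the product splitting is $n$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose first that $P(x,\ell)$ is non-empty. By Lemma~\ref{lem:based},
$\pi_0Q(x,\ell)$ is the colimit of the sets $\pi_jP_j$. For $x\times\IR^j$, the
complement of $\ell$ has dimension at least $j$. So Corollary~\ref{cor:pi} shows
that each map $\pi_jP_j\to\pi_{j+1}P_{j+1}$ is bijective.

Now suppose that $P(x,\ell)$ is empty. By Lemma~\ref{lem:nonempty}, the points
$s_+$ and $s_-$ lie in different components of $P(x^+,\ell)$. By the first case,
their images lie in different components of $Q(x^+,\ell)$. Thus $Q^+(x,\ell)$ is
empty, and so is $Q(x,\ell)$ by Lemma~\ref{lem:shift}.

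(ii) The map $P_j(F)\to\Omega P_{j+1}(F)$ is bijective on $\pi_i$ for $i\le j$,
by Corollary~\ref{cor:pi}. By Theorem~\ref{the:ww}(ii) and (iii), it is
bijective for $j<i\le j+n$ and surjective for $i=j+n+1$. By
Lemma~\ref{lem:based}, $\iota$ is therefore bijective on $\pi_i$ for $i\le n$
and surjective on $\pi_{n+1}$, at the product splitting.
\end{proof}

We prove Theorem~\ref{the:loc}(i) and (ii) by induction on $\dim V$. For $V=0$,
the source and the target of $\eta_x$ are contractible. Otherwise write
$V=V'\oplus\IR$, and use the square of Lemma~\ref{lem:ind}.

Its lower map is surjective on $\pi_0$ by Lemma~\ref{lem:iota}(i). The maps
$\eta_{x'}$ of vertical fibers are surjective on $\pi_0$ by induction. Hence so
is $\eta_x$. This proves (i).

By (i), every homotopy fiber of $\eta_x$ contains a point, that is, a product
structure $x\simeq F\times V$. The Product Structure Theorem~\cite{KS} shows
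that $F$ is smoothable. Put $x'=F\times V'$. Lemma~\ref{lem:ind} gives a fiber
sequence
\[
 \fib(\eta_{x'})\longrightarrow\fib(\eta_x)\longrightarrow\fib(\iota),
\]
where all fibers are taken through the points determined by $F$. The outer terms
are $n$-connected, by induction and by Lemma~\ref{lem:iota}(ii). So the middle
term is $n$-connected. This proves (ii).

Assertion (iii) follows from Lemma~\ref{lem:based}, the remark after it, and
Theorem~\ref{the:ww}(i).\qed

\section{Assembly maps and involutions}\label{sec:ass}

Let $B$ be as in Theorem~\ref{the:rig}, and put $\pi=\pi_1(B)$. Let $\bfK$ be
non-connective $K$-theory. For a category with involution it carries the duality
action of $C_2=\IZ/2$.

\subsection{The obstruction category}

For an additive $\pi$-category with involution $\cala$, let $\calo(\cala)$ be
the usual obstruction category over $\widetilde B$. Its objects are
$\pi$-invariant locally finite families of objects of $\cala$ over
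$\widetilde B\times[0,\infty)$. Its morphisms are equivariant matrices of
bounded propagation whose propagation in $\widetilde B$ tends to zero at
infinity. Let $\calt(\cala)$ be the full subcategory of objects supported over a
bounded interval. It is equivalent to the crossed product $\int_\pi\cala$. Put
\[
 \bfH(\cala)=\fib\bigl(\bfK\calt(\cala)\to\bfK\calo(\cala)\bigr).
\]
The underlying spectrum of $\bfH(\cala)$ is naturally $\bfK(\cala)_{h\pi}$, and
the map $\bfH(\cala)\to\bfK\calt(\cala)$ is the assembly map for the trivial
family. The analogous statement holds for $\bfL^{\langle-\infty\rangle}$.
See~\cite{CP,BR,BL}.

\begin{proposition}\label{pro:split}
The map $\bfH(\cala)\to\bfK\calt(\cala)$ has a $C_2$-equivariant retraction.
\end{proposition}

\begin{proof}
Let $\cala^k=\prod_{\pi^{k+1}}\cala$, with the diagonal $\pi$-action and the
componentwise involution. These form a cosimplicial object, coaugmented by
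$\cala$. We obtain a commutative square of spectra with $C_2$-action
\[
\xymatrix{\bfH(\cala)\ar[r]\ar[d]&\bfK\calt(\cala)\ar[d]\\
\Tot\bfH(\cala^\bullet)\ar[r]&\Tot\bfK\calt(\cala^\bullet).}
\]
It suffices to show that the left and the lower maps are equivalences. For this
we may forget the $C_2$-action.

Since $\bfK$ commutes with infinite products~\cite{Ca,KaW}, we have
\[
 \Tot\bfK(\cala^\bullet)\simeq\map(E\pi,\bfK(\cala))\simeq\bfK(\cala).
\]
As $B\pi$ is a finite complex, homotopy orbits under $\pi$ commute with
totalization. So the left map is an equivalence.

For the lower map we show that assembly is an equivalence for each $\cala^k$.
The group $\pi$ is torsionfree. By FJC and the transitivity principle, it is
enough to check this after restriction to an infinite cyclic subgroup. Such a
subgroup acts freely on $\pi^{k+1}$. So the restricted category has the form
$\prod_\IZ\calb$, with $\IZ$ acting by the shift. Its crossed product is the
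bounded category $\calc_\IZ(\calb)$ of Pedersen-Weibel~\cite{PW}.

On $\prod_\IZ K_j(\calb)$ the shift has no coinvariants, and its invariants are
the diagonal. So the source of the assembly map in degree $j$ is
$K_{j-1}(\calb)$. By naturality for the diagonal $\calb\to\prod_\IZ\calb$, the
assembly map is the composite
\[
 K_{j-1}(\calb)\longrightarrow K_j(\calb[t,t^{-1}])\longrightarrow
 K_j(\calc_\IZ(\calb)),
\]
whose first map is the Bass-Heller-Swan inclusion. This composite is the
Pedersen-Weibel isomorphism.
\end{proof}

\subsection{Decorations}

For an additive category with involution $\calc$, let $\bfK^h(\calc)$ be its
connective $K$-theory, formed without idempotent completion. Let $\bfL^h(\calc)$
be its quadratic $L$-theory. We use the following form of the Rothenberg
sequences, which is due to Weiss-Williams~\cite{WW89}. See~\cite{CII,CIV} for
the general setting.

\begin{theorem}\label{the:xi}
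There is a cartesian square, natural in $\calc$,
\[
\xymatrix{\bfL^h(\calc)\ar[r]\ar[d]_\Xi&
\bfL^{\langle-\infty\rangle}(\calc)\ar[d]^\Xi\\
\bfK^h(\calc)^{tC_2}\ar[r]&\bfK(\calc)^{tC_2}.}
\]
Let $\calc$ be the category of finitely generated free $\IZ G$-modules. Suppose
that $z\in L^h_j(\IZ G)$ and that $\Xi(z)$ is the image of
$\zeta\in\pi_j(\tau_{\ge1}\bfK(\calc))^{tC_2}$. Then the Rothenberg class of $z$
in $\widehat H^j(C_2;\Wh(G))$ is the image of $\zeta$ under the map induced by
the lowest Postnikov section and $K_1(\IZ G)\to\Wh(G)$.
\end{theorem}

Now let $q\colon M\to B$ be a $\pi_1$-surjective MAF, and put $G=\pi_1(M)$.
Choose for $\cala$ the standard coefficient category of the extension
$G\to\pi$~\cite{BR}, with the involution twisted by $w_1(M)$. Then
$\calt=\calt(\cala)$ is equivalent to the category of finitely generated free
$\IZ G$-modules. The category $\calo=\calo(\cala)$ consists of the
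$G$-equivariant geometric $\IZ$-modules on $\widetilde M\times[0,\infty)$, with
control at infinity measured in $\widetilde B$.

Proposition~\ref{pro:split} gives a $C_2$-equivariant section
$\mathbf s\colon\bfK\calo\to\bfK\calt$. The trivial units $\pm g$ lie in the
image of the assembly map. Together with Theorem~\ref{the:inj}, this gives a
decomposition
\begin{equation}\label{eq:dec}
 \Wh(G)=\Wh_c\oplus\Wh_{\mathrm{nil}}
\end{equation}
which is invariant under the involution. Here $\Wh_c$ is the image of
$\IH_1(B)$, and $\Wh_{\mathrm{nil}}=\mathbf s_*K_1(\calo)$.

\begin{proposition}\label{pro:L}
Every element of $L^h_j(\calo)$ is the image of an element of $L^h_j(\IZ G)$
whose Rothenberg class lies in $\widehat H^j(C_2;\Wh_{\mathrm{nil}})$.
\end{proposition}

\begin{proof}
For an object of $\calo$, the sum of its translates by $0,1,2,\dots$ in the
direction of $[0,\infty)$ is again an object. It is isomorphic to the sum of the
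translates by $1,2,\dots$. Hence $\pi_0\bfK^h(\calo)=0$, and
$\bfK^h(\calo)=\tau_{\ge1}\bfK\calo$.

Since $\pi$ is torsionfree and satisfies FJC, the
$\bfL^{\langle-\infty\rangle}$-assembly map for the trivial family is an
equivalence; see~\cite[Section~5.1]{FLS18}. So
$\bfL^{\langle-\infty\rangle}(\calo)\simeq0$.

Put $\Phi(\calc)=\fib(\bfK^h(\calc)^{tC_2}\to\bfK(\calc)^{tC_2})$.
Theorem~\ref{the:xi} gives a natural map $\Phi(\calc)\to\bfL^h(\calc)$, which is
an equivalence for $\calc=\calo$. The section $\mathbf s$ induces
$\bfK^h(\calo)\to\tau_{\ge1}\bfK\calt\to\bfK^h(\calt)$, and therefore a section
$\Phi(\calo)\to\Phi(\calt)$. Consequently
\[
 \bfL^h(\calo)\simeq\Phi(\calo)\longrightarrow\Phi(\calt)\longrightarrow
 \bfL^h(\calt)
\]
is a section of $\bfL^h(\calt)\to\bfL^h(\calo)$. For $z$ in its image, $\Xi(z)$
comes from $(\tau_{\ge1}\bfK\calo)^{tC_2}$ via $\mathbf s$. The second part of
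Theorem~\ref{the:xi} finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{the:rig} on MAF rigidity}\label{sec:rig}

We may assume that $M$ is connected. After lifting to a finite cover of $B$, we
may also assume that $p_0$ is $\pi_1$-surjective. We use the notation of
Section~\ref{sec:ass} with $q=p_0$.

We need the main theorem of controlled surgery in its equivariant form;
see~\cite[Sections~9, 14 and~15]{FP} and~\cite{HP,Pe}. Its connectivity
hypothesis is satisfied here, because $\widetilde M\to\widetilde B$ is an
approximate fibration with simply connected homotopy fiber.

\begin{theorem}[Controlled surgery]\label{the:surg}
Give $M\times I\times[0,\infty)$ control at infinity in $B$ by means of $p_0$.
Consider a proper degree one $\CAT$ normal map to this manifold which is a
controlled homotopy equivalence on the boundary. It has a surgery obstruction in
$L^h_{m+2}(\calo)$. If the obstruction vanishes, the map is normally cobordant,
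relative to the boundary, to a controlled homotopy equivalence. Gluing a compact
normal map to the bottom adds the image of its obstruction in
$L^h_{m+2}(\IZ G)$.
\end{theorem}

\subsection{A controlled surgery problem}

An approximate fibration is controlled homotopy equivalent to its path
fibration~\cite[Section~12]{HTW90}. A homotopy $p_0\simeq p_1$ gives a fiber
homotopy equivalence between the two path fibrations. Hence there are maps
$\varphi_t\colon M\to M$, for $t\in[0,\infty)$, with $\varphi_0=\id$ and
$p_0\varphi_t\to p_1$, which form a controlled homotopy equivalence from
$(M,p_1)$ to $(M,p_0)$. Define a self-map of $M\times I\times[0,\infty)$ by
\[
 (u,s,t)\longmapsto(\varphi_{st}(u),s,t).
\]
It is a proper homotopy equivalence, so it underlies a normal map. It is the
identity on the faces $s=0$ and $t=0$, and a controlled homotopy equivalence on
the face $s=1$. Let $\theta\in L^h_{m+2}(\calo)$ be its surgery obstruction.

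\subsection{Changing the bottom}

By Proposition~\ref{pro:L}, choose $z\in L^h_{m+2}(\IZ G)$ which maps to
$-\theta$ and whose Rothenberg class lies in the Tate cohomology of
$\Wh_{\mathrm{nil}}$. By Wall realization~\cite{Wa}, $z$ is the obstruction of a
normal cobordism, relative to the boundary, between the identity of $M\times I$
and a homotopy equivalence $W_0\to M\times I$. Thus $W_0$ is an $h$-cobordism
from $M$ to $M$, and its torsion represents the Rothenberg class of $z$. That
is,
\begin{equation}\label{eq:W0}
 \tau(W_0,M)=\nu+\alpha+(-1)^m\overline\alpha
 \qquad\text{with }\nu\in\Wh_{\mathrm{nil}},\ \alpha\in\Wh(G).
\end{equation}
Glue this normal cobordism to the bottom of our normal map. The obstruction
becomes zero. Theorem~\ref{the:surg} then gives a controlled homotopy
equivalence
\[
 \Psi\colon\calw\longrightarrow M\times I\times[0,\infty).
\]
The boundary of $\calw$ consists of $W_0$ and two copies of $M\times[0,\infty)$.
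The control maps of these two copies converge to $p_0$ and $p_1$.

\subsection{Completing the end}

Since $\Psi$ is a controlled homotopy equivalence, the end of $\calw$ is tame
over $B$, and its local fundamental groups are those of the homotopy fibers of
$p_0$. The two ends of $\partial\calw$ are completed by $(M,p_0)$ and $(M,p_1)$.
Quinn's obstruction to extending these completions lies in
$\IH_0(B)$~\cite[1.1]{Q82}. It assembles to Siebenmann's obstruction. The latter
is zero, because $\calw$ is a neighborhood of its end, has the same fundamental
group as its end, and is homotopy equivalent to $M$.

By Theorem~\ref{the:inj} the controlled obstruction vanishes. So there is a
completion $\overline\calw\to B$. The added face $W_1$ is a cobordism from
$(M,p_0)$ to $(M,p_1)$. Near infinity, $\Psi$ compares a collar of $W_1$ with
$M\times I\times[0,\infty)$, with arbitrarily fine control. Hence $W_1$ is a
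$\delta$-$h$-cobordism over $B$ for every $\delta>0$. In particular
$\tau(W_1,M)\in\Wh_c$.

\subsection{Removing the torsion}

The compact manifold $\overline\calw$ is an $h$-cobordism from $W_0$ to $W_1$,
and it is a product along the sides. Put $\beta=\tau(\overline\calw,W_0)$. By
duality, $\tau(\overline\calw,W_1)=(-1)^{m+1}\overline\beta$. Computing
$\tau(\overline\calw,M)$ in two ways gives
\begin{equation}\label{eq:W1}
 \tau(W_1,M)=\tau(W_0,M)+\beta+(-1)^m\overline\beta .
\end{equation}
Let $\lambda$ be the component of $\alpha+\beta$ in $\Wh_c$. The
decomposition~\eqref{eq:dec} respects the involution, and $\tau(W_1,M)$ lies in
$\Wh_c$. So~\eqref{eq:W0} and~\eqref{eq:W1} imply
\[
 \tau(W_1,M)=\lambda+(-1)^m\overline\lambda .
\]
By the realization part of the Thin $h$-Cobordism Theorem~\cite[1.2]{Q82}, we
can attach to $W_1$, relative to its boundary, an arbitrarily thin $h$-cobordism
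with torsion $-\lambda$. Its other end $W_1'$ is a thin $h$-cobordism from
$(M,p_0)$ to $(M,p_1)$. The attachment replaces $\beta$ by $\beta-\lambda$.
Hence~\eqref{eq:W1} gives $\tau(W_1',M)=0$.

By Theorem~\ref{the:inj}, the controlled torsion of $W_1'$ vanishes. The Thin
$h$-Cobordism Theorem therefore gives a $\CAT$ product structure on $W_1'$ whose
lines have diameter less than any prescribed $\eps>0$ in $B$. Its end map is a
$\CAT$ automorphism $h$ of $M$ such that $p_1\circ h$ is $\eps$-close to $p_0$.

The map $\Psi$ induces a map $W_1'\to M$ which is homotopic to the identity on
both ends. So $h\simeq\id$. For small $\eps$, Theorem~\ref{the:htw}(iii) shows
that $p_1\circ h$ and $p_0$ are homotopic through MAFs.

Finally, suppose that $q\circ g\simeq p$ for a homeomorphism $g$. Applying what
we have proved to $p$ and $q\circ g$ shows that $p$ and $q$ are controlled
homeomorphic. The converse is immediate. This finishes the proof of
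Theorem~\ref{the:rig}.\qed

\end{document}
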